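# Fomin–Kirillov algebras of graphs beyond the commutative quotient

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu identified the commutative quotient of the Fomin–Kirillov algebra of a graph with its Orlik–Terao algebra, and found the relations in the components supported on forests. We compute all syzygies in these components, for every graph. We then treat the much larger genus-zero quotient and identify it, for every graph, with its Nichols-algebra counterpart. For complete graphs we compute its syzygies and dimensions in every genus-zero component. The identification is sharp: modular cusp forms give Nichols relations of genus one and arbitrarily large degree.

## 1. Introduction

We work over $\mathbb Q$. The Fomin–Kirillov algebra $\mathcal E_n$ has generators $x_{ij}=-x_{ji}$ for $i\ne j$ in $[n]$, and relations
$$x_{ij}^2=0,\qquad x_{ij}x_{kl}=x_{kl}x_{ij},\qquad x_{ij}x_{jk}+x_{jk}x_{ki}+x_{ki}x_{ij}=0$$
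for distinct indices. For a graph $G$ on $[n]$, let $\mathcal E_G$ be the subalgebra generated by the edges of $G$.

The span $V$ of the generators has the braiding $c(x_{ij}\otimes x_{kl})=x_{s(k)s(l)}\otimes x_{ij}$, where $s=(i\,j)$. The Nichols algebra $\mathcal B_n$ is the quotient of $T(V)$ by the kernels of the quantum symmetrizers. Its quadratic relations are those of $\mathcal E_n$ [MS]. Let $\mathcal B_G$ be the image of $\mathcal E_G$ in $\mathcal B_n$.

### Grades and genus

The *grade* of a word is $\gamma=(d,\Pi,\sigma)$. Here $d$ is its length, $\Pi$ is the partition of $[n]$ into connected components of its support, and $\sigma\in\mathfrak S_n$ is the product of its transpositions. Grades form a monoid, which grades all the algebras above. Write $\ell(\sigma)$ for the number of cycles, and define the *genus* by
$$2g(\gamma)=d-n-\ell(\sigma)+2|\Pi|.$$

Multiplication by a generator, on either side, joins two parts of $\Pi$, splits a cycle, or joins two cycles in the same part. The genus increases by $0$, $0$ and $1$ respectively. So the words of positive genus span an ideal. We denote the quotient by a superscript $\mathrm{pl}$, for planar.

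A word is *simple* if $d=|\sigma|:=n-\ell(\sigma)$. Equivalently, its letters are distinct and form a forest [L, Prop. 2.2]. Its grade is then determined by $\sigma$, and we denote that grade by $\sigma$. Killing the nonsimple words gives $\mathcal E_G^s$. There are surjections
$$\mathcal E_G\to\mathcal E_G^{\mathrm{pl}}\to\mathcal E_G^s\to\mathcal E_G^{\mathrm{ab}}.$$

Write $\operatorname{Tor}_j(A)_\gamma$ for the grade-$\gamma$ part of $\operatorname{Tor}^A_j(\mathbb Q,\mathbb Q)$. Thus $\operatorname{Tor}_2$ is the space of minimal relations.

### Previous results

* Liu [L, Thms. 2.5, 3.10] proved that $\mathcal E_G^{\mathrm{ab}}$ is the Artinian Orlik–Terao algebra $U_G$. He also gave a basis and a presentation of $\mathcal E_G^s$, which imply this. For an $n$-cycle $\sigma$, $\dim(\mathcal E_n)_\sigma$ is the Catalan number $C_{n-1}$. He asked about these dimensions for other graphs, and whether surfaces can yield results on nonsimple words.
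* Josuat-Vergès and Nadeau [JN] proved that the noncrossing algebra is Koszul and is a quotient of a Nichols algebra. This essentially gives Theorems 1 and 2 below for complete graphs in simple grades.
* Blasiak, Liu and Mészáros [BLM] determined $\mathcal E_G$ for simply laced Dynkin diagrams and cycles, and computed its Hilbert series for graphs on at most five vertices.
* It is known that $\mathcal E_n=\mathcal B_n$ for $n\le5$. Both are infinite-dimensional for $n\ge6$ [A+]. Zhang [Z] found by computer a nonzero element of $\ker(\mathcal E_6\to\mathcal B_6)$ of degree $14$. It has genus two.

### New results

Draw a cycle $\kappa=(i_1\,\cdots\,i_m)$ as a convex polygon. Let $\Delta_G(\kappa)$ be the simplicial complex of sets of pairwise noncrossing diagonals that belong to $G$, including the empty set. Define a graded vector space $T_G(\kappa)$ as follows.

* If $m=1$, it is $\mathbb Q$ in degree $0$.
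* If $m=2$ and $i_1i_2\in G$, it is $\mathbb Q$ in degree $1$.
* If $m\ge3$ and all sides of the polygon belong to $G$, then $T_G(\kappa)_j=\widetilde H_{j-3}(\Delta_G(\kappa))$.
* Otherwise it is zero.

**Theorem 1.** *For every graph $G$ and every simple grade $\sigma$,*
$$\operatorname{Tor}_\bullet(\mathcal E_G)_\sigma\cong\bigotimes_{\kappa\text{ a cycle of }\sigma}T_G(\kappa).$$
*If $\tau_G(\sigma)$ is the Euler characteristic of the right side, then*
$$\dim(\mathcal E_G)_\sigma=\sum(-1)^r\tau_G(\sigma_1)\cdots\tau_G(\sigma_r),$$
*summed over all factorizations $\sigma=\sigma_1\cdots\sigma_r$ with $\sigma_i\ne1$ and $\sum|\sigma_i|=|\sigma|$.*

The case $\operatorname{Tor}_2$ is Liu's presentation in minimal form, and it implies $\mathcal E_G^{\mathrm{ab}}\cong U_G$ (§3.4).

The next two theorems remove the restriction to forests. For $\gamma=(d,\Pi,\sigma)$ of genus zero, put
$$F_\gamma=\prod_{B\in\Pi}\overline M_{0,\ell_B},$$
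where $\ell_B$ is the number of cycles of $\sigma$ in $B$. We take $\overline M_{0,1}$ and $\overline M_{0,2}$ to be points.

**Theorem 2.** *For every graph $G$, the map $\mathcal E_G^{\mathrm{pl}}\to\mathcal B_G^{\mathrm{pl}}$ is an isomorphism. In particular, $\mathcal B_G^{\mathrm{ab}}\cong U_G$. For every grade $\gamma$ of genus zero and length $d$,*
$$\operatorname{Tor}_j(\mathcal E_n)_\gamma\cong H^{d-j}(F_\gamma).$$

**Theorem 3.** *Let $\sigma$ have cycle type $(\mu_1,\dots,\mu_\ell)$. Let $N(\mu)$ be the dimension of $\mathcal E_n$ in the connected genus-zero grade $(n+\ell-2,\{[n]\},\sigma)$. Then $N(n)=C_{n-1}$,*
$$N(p,q)=\Big(\frac{2pq}{p+q}-1\Big)\binom{2p-1}{p}\binom{2q-1}{q},$$
*and for $\ell\ge3$,*
$$N(\mu)=\prod_i\binom{2\mu_i-1}{\mu_i}\int_{\overline M_{0,\ell}}c(\Omega^1)\prod_i\Big(\frac{2\mu_i}{1-2\mu_i\psi_i}-1\Big).$$

Here $c(\Omega^1)$ is the total Chern class of the cotangent bundle, and the $\psi_i$ are the cotangent line classes. Dimensions multiply over the parts of $\Pi$, so this gives the whole Hilbert series of $\mathcal E_n^{\mathrm{pl}}$.

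For example, the connected part of $\mathcal E_6$ in degree $6$ has dimension
$$144\cdot84+90\cdot175+40\cdot200=35846.$$
The known series for $n\le5$ give $28586$ for the disconnected part. The total, $64432$, agrees with the value listed in [BLM].

**Theorem 4.** *Let $k\ge5$, and let $s_{k+1}$ be the dimension of the space of cusp forms of weight $k+1$ for $SL_2(\mathbb Z)$. In the genus-one grade*
$$\gamma=\big(3k,\{[2k]\},(1\,2)(3\,4)\cdots(2k-1\;\,2k)\big)$$
*we have $\dim\operatorname{Tor}_2(\mathcal B_{2k})_\gamma\ge2s_{k+1}$.*

Thus $\mathcal E_{22}\to\mathcal B_{22}$ has a kernel in genus one and degree $33$, so the genus bound in Theorem 2 is optimal. Moreover, no bound independent of $n$ holds for the degrees of the defining relations of $\mathcal B_n$. We do not claim that $n=22$ is the smallest genus-one example.

## 2. Removing signs

We use Vendramin's cocycle twist [V] in the following form. Take the Clifford algebra on anticommuting elements $\xi_i$ with $\xi_i^2=1/2$, and put $\xi_{ij}=\xi_i-\xi_j$. Then $\xi_{ij}^2=1$ and
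$$\xi_{ij}\xi_{kl}=-\xi_{s(k)s(l)}\xi_{ij},\qquad s=(i\,j).\tag{1}$$
These elements lift the transpositions to the Pin group. Hence products with the same permutation $\sigma$ agree up to sign, and span a line $L_\sigma$.

For an algebra $A$ graded as above, set $A'=\bigoplus_\gamma A_\gamma\otimes L_\sigma$. In grade $\gamma$, the bar complex of $A'$ is that of $A$ tensored with $L_\sigma$. So twisting preserves dimensions and Tor.

The algebra $T(V)'$ is free on the elements $y_{ij}=y_{ji}=x_{ij}\otimes\xi_{ij}$. By (1), $\mathcal E_n'$ has the defining relations
$$y_{ij}^2=0,\qquad y_{ij}y_{kl}=-y_{kl}y_{ij},\qquad y_{ij}y_{jk}+y_{jk}y_{ki}+y_{ki}y_{ij}=0.\tag{2}$$
Also by (1), the operator $-c$ permutes words in the $y_{ij}$, without signs, by the Hurwitz move $(s,t)\mapsto(sts,s)$.

## 3. Proof of Theorem 1

### 3.1. A differential graded algebra of noncrossing graphs

Call $\Gamma\subseteq G$ *$\sigma$-admissible* if its connected components are the cycles of $\sigma$, and each component is noncrossing in its polygon. Let $R_G^\sigma$ have basis $(e_\Gamma,\sigma)$ for admissible $\Gamma$. Here $e_\Gamma$ is the exterior product of the edges of $\Gamma$, in some fixed order.

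Grade $R_G^\sigma$ by the number of edges. Its differential $\partial$ is the alternating sum of edge deletions, omitting those that disconnect a component. This is a relative simplicial chain complex.

On $R_G=\bigoplus_\sigma R_G^\sigma$, define
$$(e_\Gamma,\sigma)(e_\Lambda,\rho)=(e_\Gamma\wedge e_\Lambda,\sigma\rho)$$
if $|\sigma\rho|=|\sigma|+|\rho|$, and let the product be zero otherwise.

Lengths add exactly when spanning forests of $\Gamma$ and $\Lambda$ are edge-disjoint and their union is a forest. In that case $\sigma\rho$ is computed by repeatedly applying
$$(v\,a_1\cdots a_p)(v\,b_1\cdots b_q)=(v\,b_1\cdots b_q\,a_1\cdots a_p).\tag{3}$$
So $\Gamma\cup\Lambda$ is $\sigma\rho$-admissible, and $\sigma\rho$ induces the original cyclic orders on the components of $\Gamma$ and $\Lambda$. Each circuit of the union lies in $\Gamma$ or in $\Lambda$, so $\partial$ is a graded derivation.

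A *block* of a graph is a bridge or a maximal 2-connected subgraph. For a block $B$ of a $\sigma$-admissible graph, let $\sigma_B$ be the cycle that $\sigma$ induces on its vertices.

**Lemma 5.** *Let $\Gamma$ be connected and $\sigma$-admissible, with $n\ge2$. There is a connected poset $P_\Gamma$ on its blocks such that the product of all the $\sigma_B$, in a given order, equals $\sigma$ exactly when that order is a linear extension of $P_\Gamma$.*

*Proof.* Read the polygon starting at a cut vertex $v$. Since $\Gamma$ is noncrossing, the components of $\Gamma-v$ occupy consecutive intervals. Order the blocks containing $v$ by the reverse order of these intervals. The incidence graph of blocks and cut vertices is a tree, so these orders generate a connected poset.

The claim is trivial for one block. Otherwise fix a cut vertex $v$. Cycles $\sigma_B$ in different branches at $v$ commute unless both contain $v$. Any product can therefore be sorted into one cycle per branch, in the order in which the blocks containing $v$ occur. By (3), it equals $\sigma$ exactly when this order is the prescribed one and each branch gives the cycle induced by $\sigma$. Apply induction to the branches. ∎

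In particular, every admissible forest is, up to sign, a product of its edges in $R_G$.

### 3.2. The homology of $R_G$

The filtration in the next proof adapts Liu's signatures from trees to connected graphs.

**Lemma 6.** *Let $\sigma=(1\,2\cdots n)$. The homology of $R_G^\sigma$ is concentrated in degree $n-1$ and injects into that of $R_{K_n}^\sigma$. The latter has dimension $C_{n-1}$.*

*Proof.* We use induction on $n$, the case $n=1$ being trivial. For admissible $\Gamma$, let
$$A(\Gamma)=\{1=a_0<\dots<a_s\}$$
be the set of vertices reachable from $1$ by increasing paths.

Let $v\notin A(\Gamma)$, and let $a$ be the largest element of $A(\Gamma)$ below $v$. Then $v$ has no neighbour $u\le a$. For $u\in A(\Gamma)$ this holds by definition. For other $u$, the edge $uv$ would cross an increasing path from $1$ to $a$. Connectedness now gives $a_s=n$.

If $a_{i-1}<v<a_i$, then $v$ also has no neighbour beyond $a_i$, because that edge would cross the last edge of an increasing path to $a_i$.

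Consequently, graphs with $A(\Gamma)=A$ correspond bijectively to the following independent choices of subgraphs of $G$:

* a noncrossing graph on $A$ in which every vertex except $a_0$ has a smaller neighbour;
* a connected noncrossing graph on each interval $(a_{i-1},a_i]$.

Deleting an edge can only shrink $A(\Gamma)$. Filtering by $|A(\Gamma)|$ therefore gives the associated graded complex
$$\bigoplus_A D_G(A)\otimes\bigotimes_{i=1}^sR_G^{(a_{i-1}+1\,\cdots\,a_i)},\tag{4}$$
where $D_G(A)$ is spanned by graphs of the first kind.

To compute the homology of $D_G(A)$, relabel $A$ as $0,\dots,s$. Define $p(i)$ recursively as the largest $j<i$ such that $ji\in G$ crosses none of the previously chosen edges $\{p(i'),i'\}$. Stop if there is no such $j$. If the process finishes, it produces a *greedy tree*.

For any other basis graph, let $i\ge1$ be the first vertex whose set of smaller neighbours is not $\{p(i)\}$. The graph itself shows that $p(i)$ is defined, and $i$ has a neighbour $j<p(i)$. The edge $\{p(i),i\}$ crosses no earlier edge, by construction. It crosses no later edge, since that edge would also cross $ji$. So it can be freely added or removed without changing $i$.

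The differential cannot decrease $i$. On each graded piece of the resulting filtration, exterior multiplication by $\{p(i),i\}$ is a contracting homotopy. Hence $H(D_G(A))$ has the greedy tree as a basis if that tree exists, and is zero otherwise.

Every tree in $D_{K_n}(A)$ has nonzero homology class. To see this, order edges by their larger endpoints and send every tree to $1$. The boundary of a graph with $s+1$ edges consists of two trees with opposite signs, so this functional kills boundaries. Thus $H(D_G(A))$ injects into $H(D_{K_n}(A))\cong\mathbb Q$.

Concentration and injectivity now follow from (4) and induction. For complete graphs, the generating function $h(x)$ of the dimensions satisfies $h=x/(1-h)$, which gives the Catalan numbers. ∎

The edges satisfy (2) in $H(R_{K_n})$, the last relation being the boundary of a triangle. They generate this algebra, by Lemmas 5 and 6. We obtain a surjection $(\mathcal E_n^s)'\to H(R_{K_n})$. It is bijective by Liu's Catalan count, since both sides factor over the cycles of $\sigma$. The injectivity in Lemma 6 then gives
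$$H(R_G)\cong(\mathcal E_G^s)'\quad\text{for every }G.\tag{5}$$

### 3.3. The bar complex

The algebra of a disjoint union of graphs is the tensor product of their algebras [L, §2.1]. By the Künneth formula we may assume that $\sigma$ is an $n$-cycle. The cases $n\le2$ are immediate, so let $n\ge3$.

Consider the double complex
$$\bigoplus_r\ \bigoplus R_G^{\sigma_1}\otimes\dots\otimes R_G^{\sigma_r},$$
summed over the factorizations in Theorem 1, with $\partial$ and the bar differential. Its total degree is $r$ plus the number of edges. Taking $\partial$-homology first and using (5), we see that its homology in total degree $j+n-1$ is $\operatorname{Tor}_j(\mathcal E_G)_\sigma$.

Now take bar homology first. The bar differential preserves the union $\Gamma$ of the graphs. By Lemma 5, basis elements with union $\Gamma$ correspond to chains of order ideals
$$\varnothing=I_0\subsetneq I_1\subsetneq\dots\subsetneq I_r=P_\Gamma.$$
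Normalize their signs so that the product is $e_\Gamma$. We obtain, up to a shift, the augmented chain complex of the poset of nonempty proper ideals of $P_\Gamma$.

Suppose $\Gamma$ has more than one block. Since $P_\Gamma$ is connected, its set $I_{\min}$ of minimal elements is a proper ideal. The inclusions $I\supseteq I\cap I_{\min}\subseteq I_{\min}$ contract the poset of ideals, so $\Gamma$ contributes nothing.

Only 2-connected graphs survive, all with $r=1$. A noncrossing graph on a polygon is 2-connected exactly when it contains all the sides. The remaining differential deletes diagonals, so it is that of $\Delta_G(\sigma)$. A graph with $m$ diagonals has total degree $1+n+m$. It therefore has $j=m+2$ and simplicial dimension $j-3$. This proves the formula for Tor.

The Hilbert series in the completed monoid algebra of grades is inverse to the Euler characteristic series of Tor:
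$$\Big(\sum_\gamma\dim A_\gamma\,[\gamma]\Big)^{-1}=\sum_{\gamma,j}(-1)^j\dim\operatorname{Tor}_j(A)_\gamma\,[\gamma].\tag{6}$$
This gives the dimension formula. ∎

### 3.4. Recovering Liu's theorem

By Theorem 1, $\operatorname{Tor}_2(\mathcal E_G)_\sigma$ is one-dimensional if $\sigma$ consists of two disjoint edges of $G$ or traces a chordless cycle of $G$. Otherwise it vanishes. The corresponding relations are commutation and the cycle relation of [BLM],
$$\sum_{a\in\mathbb Z/m}x_{i_ai_{a+1}}x_{i_{a+1}i_{a+2}}\cdots x_{i_{a-2}i_{a-1}}=0.$$
These therefore generate all relations in simple grades, including the relations of cycles with chords.

In the commutative quotient, multiplying a cycle relation by one of its edges kills the product of all its edges. So squares and cycle relations already kill all nonsimple words, and they present $\mathcal E_G^{\mathrm{ab}}$. This is the presentation of $U_G$ in [OT].

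## 4. Proof of Theorem 2

### 4.1. Two cited results

Put $S=\operatorname{Sym}^d\mathbb C$, and let $S^\circ$ be the locus of distinct points.

**Kapranov–Schechtman** [KS, Thms. 3.3.1, 3.3.3; see also Ma, §1.3]. Let $V$ be an object of a braided abelian category in characteristic zero, with biexact tensor product. Let $\mathcal L$ be the local system on $S^\circ$ with fibre $V^{\otimes d}$ on which the braid generators act by $-c$. Then the degree-$d$ part of $\operatorname{Tor}_j$ of the Nichols algebra is $H^{-j}(S,IC(\mathcal L))$. The signs and shifts are normalized so that $\mathbb Q[x]/(x^2)$ corresponds to $\mathbb Q_S[d]$.

We apply this in the category of $\mathfrak S_n$-modules compatibly graded by pairs $(\Pi,\sigma)$, with $\sigma$ preserving each part of $\Pi$. The braiding $u\otimes v\mapsto\sigma_u(v)\otimes u$ preserves this grading. Thus
$$\operatorname{Tor}_j(\mathcal B_n)_\gamma\cong H^{-j}(S,IC(\mathcal L_\gamma)).\tag{7}$$
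By §2, $\mathcal L_\gamma$ is the permutation local system of the Hurwitz action on words of grade $\gamma$. A link with intersection cohomology of compactified Hurwitz spaces was suggested in [KS].

**Fantechi–Pandharipande** [FP]. The branch divisor extends to a morphism from the space of degree-$n$, genus-$g$ stable maps $f:C\to\mathbb P^1$ to $\operatorname{Sym}^{2n+2g-2}\mathbb P^1$. Suppose a connected component of $f^{-1}(x)$ has arithmetic genus $h$, with $h=0$ for a point. If it meets noncontracted branches of local degrees $e_1,\dots,e_m$, it contributes
$$2h-2+\sum_{i=1}^m(e_i+1)\tag{8}$$
to the multiplicity of $x$.

### 4.2. A small resolution

Let $\gamma$ be connected of genus zero, with cycle type $\mu$, so that $d=n+\ell-2$. As in [ELSV] and [GV], we use stable maps with prescribed poles. Let $Z_\gamma$ parametrize:

* a genus-zero stable map $f:C\to\mathbb P^1$ with $f^*\infty=\sum\mu_ip_i$, for distinct labelled smooth points $p_i$;
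* vectors $v_i\in T_{p_i}C$ such that $v_i^{\otimes\mu_i}$ is the leading coefficient of $f$ at $p_i$.

The $v_i$ choose branches of $f^{1/\mu_i}$. They thereby label the sheets near infinity by $[n]$, with monodromy $\sigma$. Removing $(n-\ell)[\infty]$ from the branch divisor defines $\beta:Z_\gamma\to S$.

**Lemma 7.** *$Z_\gamma$ is a smooth quasiprojective variety of dimension $d$, and $\beta$ is proper.*

*Proof.* On a prestable genus-zero curve, $\mathcal O(\sum\mu_ip_i)$ has $h^1=0$ and $h^0=n+1$. Its sections form a vector bundle over the stack of $\ell$-pointed prestable genus-zero curves, which is smooth of dimension $\ell-3$. The stack $Z_\gamma$ is finite étale over an open part of this bundle. It is therefore smooth of dimension $d$.

An automorphism preserving the $v_i$ is trivial on every noncontracted component, and then on all of $C$ by stability. So $Z_\gamma$ has no automorphisms. It is separated and quasi-finite over the projective coarse space of stable maps, hence quasiprojective.

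For properness, take a one-parameter family whose image under $\beta$ converges, and form its limit as a stable map. The monodromy around a large circle is unchanged. So the limit has $\ell$ branches over $\infty$, of degrees $\mu_i$. Its branch multiplicity there is $n-\ell$.

By (8), $\sum(1-h)=\ell$, summed over the at most $\ell$ connected components of $f^{-1}(\infty)$. Each component thus has genus zero and meets just one branch. By stability it is a smooth point. The $p_i$ and $v_i$ therefore extend to the limit. ∎

For a general genus-zero grade, let $Z_\gamma$ be the product of these spaces over the parts of $\Pi$, and let $\beta$ add the branch divisors.

**Lemma 8.** *For distinct $x_1,\dots,x_r$, there is a bijective morphism*
$$\coprod F_{\gamma_1}\times\dots\times F_{\gamma_r}\longrightarrow\beta^{-1}\Big(\sum d_a[x_a]\Big),$$
*where the union is over factorizations $\gamma=\gamma_1\cdots\gamma_r$ with $\gamma_a$ of length $d_a$.*

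*Proof.* Fix standard loops around the $x_a$. By Riemann existence, the labelled cover away from these points is determined by local monodromies $\sigma_a$ with product $\sigma$. The cycles of $\sigma_a$ are the branches over $x_a$. The connected components of $f^{-1}(x_a)$ group these cycles into a partition $\Pi_a$.

A component meeting $m$ branches is a smooth point if $m=1$ and a node if $m=2$. If $m\ge3$, it is an arbitrary stable $m$-pointed genus-zero curve. Formula (8) says that $\gamma_a=(d_a,\Pi_a,\sigma_a)$ has genus zero. The join of the $\Pi_a$ records the connected components of $C$, so $\prod\gamma_a=\gamma$.

Conversely, all factors of $\gamma$ have genus zero, and the corresponding data glue to a stable map. The degree of its branch divisor forces each connected component to have genus zero. ∎

For a part $B$ with $\ell_B\ge3$, we have $(|B|+\ell_B-2)-2(\ell_B-3)\ge4$. Hence
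$$\dim F_\gamma>0\quad\Longrightarrow\quad2\dim F_\gamma\le d-4.\tag{9}$$

The stratum of $S$ in Lemma 8 has codimension $\sum(d_a-1)$. By (9), this exceeds twice the fibre dimension whenever the latter is positive. Thus $\beta$ is a small map. Over $S^\circ$ it is the Hurwitz cover, so
$$R\beta_*\mathbb Q[d]=IC(\mathcal L_\gamma).$$

Scaling contracts $S$ to $d[0]$ and preserves the strata. The global cohomology of this complex is therefore its stalk at $d[0]$. By (7) and Lemma 8,
$$\operatorname{Tor}_j(\mathcal B_n)_\gamma\cong H^{d-j}(F_\gamma).\tag{10}$$

By (9), this vanishes for $j=2$ and $d\ge3$. So every minimal relation of $\mathcal B_n$ of genus zero is quadratic. Factors of a genus-zero grade have genus zero, so all relations in such a grade follow from quadratic ones.

Hence $\mathcal E_n^{\mathrm{pl}}\cong\mathcal B_n^{\mathrm{pl}}$, and restriction gives the isomorphism for every $G$. The bar complexes of $\mathcal E_n$ and $\mathcal B_n$ agree in genus zero, so (10) completes the proof. ∎

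## 5. Proof of Theorem 3

Let $\mathcal F$ be the space of functions on $S$ that are constant on the multiplicity strata. Define
$$I(\varphi)=\int_{\operatorname{Sym}^d\mathbb R}\varphi\,d\chi_c=\sum_{d_1+\dots+d_r=d}(-1)^r\varphi\Big(\sum_a d_a[a]\Big),$$
summing over compositions of $d$. Pushforward of functions means integration along fibres with respect to Euler characteristic. Equation (6), Theorem 2 and Lemma 8 give
$$N(\mu)=(-1)^dI(\beta_*1).\tag{11}$$

We compute $I$ by localization. Choose a common multiple $m$ of the $\mu_i$. Let $s\in\mathbb T=\mathbb C^*$ act by $f\mapsto s^mf$ and $v_i\mapsto s^{m/\mu_i}v_i$. Write $\epsilon$ for the weight of $s^m$. The tangent weights of $S$ at the origin are $\epsilon,2\epsilon,\dots,d\epsilon$.

Ohmoto [O] constructs a linear transformation $c_*^{\mathbb T}$ from invariant constructible functions to equivariant homology. It commutes with proper pushforward, and sends $1_Y$ to $c^{\mathbb T}(TY)\cap[Y]$ for smooth $Y$. Write $c_*^{\mathbb T}(\varphi)=P_\varphi(\epsilon)[S]$, and put
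$$J(\varphi)=\frac{P_\varphi(\epsilon)}{d!\,\epsilon^d}\bigg|_{\epsilon=-1/2}.$$
For a proper equivariant map $\nu:Y\to S$ with $Y$ smooth, localization gives
$$J(\nu_*1)=\int_{Y^{\mathbb T}}c(TY^{\mathbb T})\prod_w\Big(1+\frac1w\Big)\bigg|_{\epsilon=-1/2}.\tag{12}$$
Here $w$ runs over the equivariant Chern roots of the normal bundle of the fixed locus.

**Lemma 9.** *$I=J$ on $\mathcal F$.*

*Proof.* For $\sum_a am_a=d$, consider
$$\nu:\prod_a\operatorname{Sym}^{m_a}\mathbb C\to S,\qquad(D_a)\mapsto\sum aD_a.$$
This map is finite and birational onto the closure of a stratum. By triangularity, the functions $\nu_*1$ form a basis of $\mathcal F$.

We have $I(\nu_*1)=\prod_a\chi_c(\operatorname{Sym}^{m_a}\mathbb R)$. By (12), $J(\nu_*1)=\prod_a\prod_{j=1}^{m_a}(1-2/j)$. In both products, the factor indexed by $a$ is $1$, $-1$ or $0$ according as $m_a=0$, $m_a=1$ or $m_a\ge2$. ∎

Apply (12) to $Z_\gamma$, first with $\ell\ge3$. The fixed locus is $\beta^{-1}(d[0])=\overline M_{0,\ell}$. Its points are contracted curves with $\ell$ attached lines, mapping by $z\mapsto z^{\mu_i}$.

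The description in Lemma 7 gives the following normal Chern roots:

* $\epsilon$, from adding a constant to $f$;
* $j\epsilon/\mu_i$ for $1\le j<\mu_i$, from the coefficient of $z^{\mu_i-j}$ on the $i$th line;
* $\epsilon/\mu_i-\psi_i$, from smoothing the $i$th attaching node.

Variations of the leading coefficients cancel against rescalings of the lines. At $\epsilon=-1/2$, the three kinds of roots contribute
$$-1,\qquad(-1)^{\mu_i-1}\binom{2\mu_i-1}{\mu_i},\qquad1-\frac{2\mu_i}{1+2\mu_i\psi_i}.$$
Thus (11) becomes
$$N(\mu)=-\prod_i\binom{2\mu_i-1}{\mu_i}\int_{\overline M_{0,\ell}}c(T\overline M_{0,\ell})\prod_i\Big(1-\frac{2\mu_i}{1+2\mu_i\psi_i}\Big).$$
Extract $(-1)^\ell$ from the last product. Then change the sign of all classes of odd complex degree, which multiplies the integral by $(-1)^{\ell-3}$. This gives the stated formula.

For $\mu=(p,q)$, the fixed locus is a point, given by two lines meeting at one node. The roots of the third kind are replaced by the single weight $\epsilon/p+\epsilon/q$. It contributes $1-2pq/(p+q)$, which gives the formula for $N(p,q)$.

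For $\mu=(n)$, the space $Z_\gamma$ consists of monic polynomials of degree $n$ up to translation. Its weights are $j\epsilon/n$ for $2\le j\le n$. Hence $N(n)=\prod_{j=2}^n(2n-j)/j=C_{n-1}$. ∎

## 6. Proof of Theorem 4

Now let $d=3k$. We construct an affine partial compactification of the Hurwitz cover, and show that part of its compactly supported cohomology gives relations.

### 6.1. The variety

Let $M=M_{1,k}$. Since $k\ge5$, it is a fine moduli space, smooth of dimension $k$. It is affine, because $M_{1,1}$ has affine coarse space and the forgetful maps are affine. Let $\mathbb E$ be its Hodge line bundle, and set
$$Q=\Big\{(t,b)\in(\mathbb E^\vee)^{\oplus k}\times\mathbb C^k:\ \sum t_ib_i=0\Big\}.$$

Choose a local generator $\omega$ of $\mathbb E$ and put $z_i=\int_{p_i}\omega$. The ratios $t_i/z_i$ do not depend on this choice. By the residue theorem and Serre duality, the equation of $Q$ is exactly the condition for a meromorphic function $f$ to exist with principal parts
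$$(t_i/z_i)^2+b_i(t_i/z_i)$$
at the $p_i$ and no other poles.

Such functions form an $\mathbb A^1$-bundle $X\to Q$. The variety $X$ is affine of dimension $d$, and is locally a hypersurface in a smooth variety.

Blow up the universal curve over $(\mathbb E^\vee)^{\oplus k}$ along the loci $z_i=t_i=0$, and pull back to $X$. In the chart $z_iw_i=t_i$, we have
$$f=w_i^2+b_iw_i+(\text{a holomorphic function of }z_i).$$
This gives a family of genus-one stable maps with $k$ double poles. Its finite branch divisor defines $h:X\to S$, with three properties.

1. Over $S^\circ$, the map $h$ is the Hurwitz cover for $\gamma$. Indeed, (8) excludes nodes, so all $t_i\ne0$. The $t_i$ are then the square roots $v_i$ of the leading coefficients.
2. On $E=\{t=0\}=M\times\mathbb A^{k+1}$, the map $h$ is the projection followed by the finite map
$$\alpha(b,u)=2k[u]+\sum_i[u-b_i^2/4].$$
Here $u$ is the constant value of $f$ on the elliptic component.
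3. On $X\setminus E$, the map $h$ is quasi-finite. No component is contracted there. So a branch divisor leaves finitely many choices for the normalized cover and for the points $p_i$, which are poles or lie over branch points. These data determine the $t_i$ and $b_i$ up to signs.

### 6.2. A lower bound for relations

We use the following standard facts [BBD, Sa].

* The shifted constant sheaf on a local complete intersection is perverse.
* For an affine map $h$, the functor $Rh_!$ is left exact for the perverse t-structure.
* In the theory of mixed Hodge modules, $Rh_!$ does not increase weights, and pure modules decompose by strict support.

**Lemma 10.** $\dim\operatorname{Tor}_2(\mathcal B_{2k})_\gamma\ge\dim\operatorname{Gr}^W_{d+2}H_c^{d+2}(X)$.

*Proof.* The complex $K=Rh_!\mathbb Q_X[d]$ has weights at most $d$ and lies in perverse degrees $\ge0$. The decomposition of $X$ into $X\setminus E$ and $E$ gives a triangle $K'\to K\to K''\to$.

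By property 3, $K'$ is a constructible sheaf placed in degree $-d$. In particular, it lies in perverse degrees $\le0$.

By property 2, each ${}^pH^j(K'')$ is a direct sum of copies of the semisimple perverse sheaf $\mathcal A=\alpha_*\mathbb Q[k+1]$. Moreover,
$$H_c^i(S,\mathcal A)=0\quad\text{for }i\ne k+1.\tag{13}$$

For $j>0$ we have ${}^pH^j(K)\cong{}^pH^j(K'')$. Put $P={}^pH^0(K)$. Then (13) gives
$$H_c^{d+2}(X)=H_c^2(S,K)\cong H_c^2(S,P).$$

Let $\overline P=P/W_{d-1}P$. The group $H_c^2(S,W_{d-1}P)$ has weights at most $d+1$. Therefore
$$\dim H_c^2(S,\overline P)\ge\dim\operatorname{Gr}^W_{d+2}H_c^{d+2}(X).$$

By purity and property 1, $\overline P=IC(\mathcal L_\gamma)\oplus\mathcal N$, where $\mathcal N$ is supported on a proper closed subset. The cohomology sheaves of $\mathcal N$ lie in degrees greater than $-d$. Hence
$$\operatorname{Hom}({}^pH^0(K'),\mathcal N)=\operatorname{Hom}(K',\mathcal N)=0.$$

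The exact sequence ${}^pH^0(K')\to P\to{}^pH^0(K'')\to0$ now shows that $\mathcal N$ is a quotient of ${}^pH^0(K'')$. It is thus a summand of a sum of copies of $\mathcal A$, and $H_c^2(S,\mathcal N)=0$ by (13).

Finally, $H_c^2(S,IC(\mathcal L_\gamma))$ is dual to $H^{-2}(S,IC(\mathcal L_\gamma))$, which is $\operatorname{Tor}_2(\mathcal B_{2k})_\gamma$ by (7). ∎

### 6.3. Cusp forms

Let $Q_0=\{\sum t_ib_i=0\}\subset\mathbb C^{2k}$. The complement of $\{t=0\}\cong\mathbb A^k$ in $Q_0$ is a vector bundle of rank $k-1$ over $\mathbb C^k\setminus0$. Its compactly supported cohomology lies in degrees $2k-1$ and $4k-2$. Hence $H_c^{2k}(Q_0)=\mathbb Q(-k)$.

The discriminant trivializes $\mathbb E^{12}$. So $Q=(M'\times Q_0)/\mu_{12}$ for a $\mu_{12}$-torsor $M'\to M$. The group $\mu_{12}$ acts on $Q_0$ through the connected group that scales $t$, and hence acts trivially on its cohomology. It follows that
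$$H_c^\bullet(Q)=H_c^\bullet(M)\otimes H_c^\bullet(Q_0).$$
Thus $H_c^{d+2}(X)=H_c^{3k}(Q)(-1)$ contains $H_c^k(M)(-k-1)$ as a summand. Lemma 10 gives
$$\dim\operatorname{Tor}_2(\mathcal B_{2k})_\gamma\ge\dim\operatorname{Gr}^W_kH_c^k(M).$$

The boundary of $\overline M_{1,k}$ has dimension $k-1$, so its cohomology has no Hodge types $(k,0)$ or $(0,k)$. The map $H_c^k(M)\to H^k(\overline M_{1,k})$ is therefore surjective on these two types.

It is classical that $H^{k,0}(\overline M_{1,k})$ is the space of cusp forms of weight $k+1$; see [CF]. The two types together contribute $2s_{k+1}$, which proves Theorem 4. ∎
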